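\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\renewcommand{\emph}{\textbf}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{Lang's conjecture on function fields of real varieties without real points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$C_n$ fields, real varieties, Hasse principle, $u$-invariant}
\subjclass[2020]{11E76 (primary), 14G05, 14P05, 12D15 (secondary)}

\begin{abstract}
  Lang conjectured in 1953 that the function field of an
  $n$-dimensional real variety without real points is a $C_n$ field.
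  We prove this conjecture, for systems of forms of arbitrary degrees
  and over every real closed field.  For curves we bound the degree of
  a solution, and we deduce that a real Fano complete intersection
  without real points contains a geometrically rational curve.  We also
  extend the theorem to function fields over iterated Laurent series
  fields.  Finally, we show that every field of transcendence degree
  $n$ over a real closed field, formally real or not, has $u$-invariant
  at most $2^{n+1}$.
\end{abstract}

\maketitle


\section{Introduction}

Let $n\ge 0$ be an integer.  A field is called \emph{$C_n$} if every
form of degree $d$ over it in more than $d^n$ variables has a
nontrivial zero.  By the work of Tsen, Lang and Nagata (see
\cite{Lang52}, \cite{Nagata}), a field of transcendence degree $n$ over
an algebraically closed field is $C_n$.  Now let $F$ have transcendence
degree $n$ over a real closed field $R$.  If $F$ can be ordered, then no
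sum of squares is isotropic over $F$, so $F$ is not $C_i$ for any $i$.
Lang \cite{Lang53} conjectured that this is the only obstruction:
\textit{if $F$ has no ordering, then $F$ is $C_n$.}  For the function
field of a smooth variety $X$, the hypothesis says that
$X(R)=\emptyset$.  In this paper we prove Lang's conjecture.

Lang himself treated forms of odd degree.  In even degree, the known
results concern mostly quadratic forms.  These were handled by Witt
\cite{Witt37} for $n=1$, and by Benoist \cite{Benoist} for $n=2$, using
Hodge theory.  For arbitrary $n$, Pfister \cite{Pfister67} showed that
$-1$ is a sum of $2^n$ squares in $F$, which is the conjecture for the
form $z_0^2+\cdots+z_{2^n}^2$.  To our knowledge the conjecture was open
for general quadratic forms when $n\ge 3$, and for forms of even degree
$d\ge4$ already over the function field of the conic
$x_0^2+x_1^2+x_2^2=0$.  We refer to \cite{Pfister95}, \cite{Benoist} and
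\cite{BW} for background and related problems.

One step in our argument for curves is a real analogue of the way in
which Tengan \cite{Tengan} splits
Brauer classes on a $p$-adic curve.  He checks the splitting only at the
closed points, and lets Lichtenbaum's Hasse principle
\cite{Lichtenbaum} supply the resulting identity in the function field.
Over the reals, the corresponding Hasse principle is due
to Witt.  On a curve without real points the class of Hamilton's
quaternions vanishes at every closed point.  It is therefore split, and
we obtain functions, not all zero, with
\[
  e_0^2+e_1^2+e_2^2=0 .
\]
In higher dimension the Artin--Lang theorem gives such an identity with
more terms.

What we add is a way of converting this one identity into a zero of an
arbitrary form $f$.  Among the vectors $z$ of bounded degree and length
one, choose one that makes $f(z)$ as small as possible.  A dimension
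count, the same as in Tsen's theorem, gives a direction $\nu$ along which
$f$ is stationary at $z$.  The second order variations of $f$ in the
directions $e_a\nu$ add up to zero, and this is incompatible with
minimality unless $f(z)=0$.  For the identity $1^2+(\sqrt{-1})^2=0$ this
is a form of the classical minimum modulus principle.  Second order
conditions along syzygies have also been used in the study of sums of
squares, by Legat, Yuan and Parrilo \cite{LYP} and by Blekherman, Sinn,
Velasco and Zhang \cite{BSVZ}.

The minimum principle is proved in section~\ref{sec:minimum}.  In
section~\ref{sec:curves} we apply it to curves, where it gives an
explicit bound for the degree of a solution (theorem~\ref{thm:curves}).
As a consequence, a real Fano complete intersection without real points
contains a geometrically rational curve (corollary~\ref{cor:rational}).
Koll\'ar has asked whether this holds for all rationally connected
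varieties of positive dimension (see \cite{AK}, \cite{BW}); we do not
treat that more general question.  Lang's conjecture in all dimensions
is theorem~\ref{thm:main}.  In section~\ref{sec:laurent} we show that a
field without orderings, of transcendence degree $n$ over
$R((t_1))\cdots((t_s))$, is $C_{n+s}$ (theorem~\ref{thm:laurent}).

The last section is about the $u$-invariant of Elman and Lam.  Pfister
\cite{Pfister82} conjectured that $u(F)\le 2^n$ for every field $F$ of
transcendence degree $n$ over $R$.  This is known for $n\le 2$
(\cite{Witt37}, \cite{Benoist}).  The general bounds that we know of, due
to Elman and Lam \cite{EL} and to Becher \cite{Becher}, are asymptotic
to $2^{n+2}$.  Theorem~\ref{thm:main} proves Pfister's conjecture when
$F$ has no ordering.  When $F$ has an ordering we obtain
$u(F)\le 2^{n+1}$ (corollary~\ref{cor:u}), which falls short of the
conjecture by a factor of~$2$.


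\section{Notation and setup}\label{sec:setup}

Rings are commutative, and
\begin{itemize}
\item $R$ is a real closed field;
\item a field is \emph{nonreal} if $-1$ is a sum of squares in it or,
  equivalently, if it has no ordering;
\item $f_1,\ldots,f_r$ denote forms in $N$ variables, of degrees
  $d_1,\ldots,d_r\ge1$;
\item a field $F$ is \emph{$C_n$ for systems} if any such forms over $F$
  have a common zero in $F^N\smallsetminus\{0\}$ whenever
  $N>d_1^n+\cdots+d_r^n$.
\end{itemize}
Taking $r=1$, we see that a field which is $C_n$ for systems is $C_n$.

Let $f$ be a form over a ring $S$, and let $z,v\in S^N$.  We define $f'$
and $f''$ by the expansion
\[
  f(z+tv)=f(z)+t\,f'(z;v)+t^2f''(z;v)+\cdots
\]
in $S[t]$.  Thus $f'(z;v)=\sum_i \partial_if(z)\,v_i$ is linear in $v$,
while $f''(z;v)$ is quadratic in $v$.  In particular
\begin{equation}\label{eq:scaling}
  f'(z;ev)=e\,f'(z;v),\qquad f''(z;ev)=e^2f''(z;v)\qquad(e\in S).
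\end{equation}
The same notation is used for polynomial maps between finite dimensional
$R$-vector spaces.

If $k\subset F$ are fields and $V\subset F$ is a $k$-subspace containing
$1$, then $V^m$ is the $k$-span of the products of $m$ elements of $V$,
with $V^0=k$.  The space of $N$-tuples of elements of $V^m$ is written
$(V^m)^N$.


\section{Some auxiliary facts}

We list here the known results on which the proofs depend.

\subsection{The Hasse principle}

The real counterpart of Lichtenbaum's theorem is the following
(\cite{Witt34}; see also \cite{DK}).

\begin{theorem}[Witt]\label{thm:witt}
  Let $C$ be a smooth projective geometrically connected curve over
  $\RR$.  A class in $\Br(C)$ is zero if its value at every closed point
  of $C$ is zero.
\end{theorem}

In higher dimension we use instead the following statement
(\cite{Lang53}; see also \cite{BCR}, chapters 4 and 7).

\begin{theorem}[Artin--Lang]\label{thm:artinlang}
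  Let $X$ be a smooth integral variety over $R$.  Then $R(X)$ is nonreal
  if and only if $X(R)=\emptyset$.
\end{theorem}

\subsection{Hilbert functions}

\begin{lemma}\label{lemma:hilbert}
  Let $F$ be a field of transcendence degree at most $n$ over a field
  $k$.  Let $V\subset F$ be a finite dimensional $k$-subspace containing
  $1$, and put $h(m)=\dim_kV^m$.  Then for all integers $d\ge1$, $a$
  and $b$,
  \[
    \lim_{m\to\infty}\frac{h(dm+a)}{h(m+b)}
  \]
  exists and is at most $d^n$.
\end{lemma}

\begin{proof}
  The graded domain $\bigoplus_m V^mT^m\subset F[T]$ is generated over
  $k$ by finitely many elements of degree one.  Its dimension is
  $\delta+1$, where $\delta\le n$ is the transcendence degree of $k(V)$
  over $k$.  So $h(m)$ agrees for large $m$ with a polynomial of degree
  $\delta$ (\cite{AM}, chapter~11), and the limit is $d^\delta$.
\end{proof}

\subsection{Real closed fields and henselian fields}

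For $R=\RR$ the next lemma is the extreme value theorem.  In general it
follows from \cite{BCR}, theorem~2.5.8.

\begin{lemma}\label{lemma:extreme}
  Let $l\ge1$.  A polynomial function on $R^l$ attains a minimum on the
  sphere $x_1^2+\cdots+x_l^2=1$.
\end{lemma}

The last fact is needed only in section~\ref{sec:laurent}
(\cite{AxKochen}, \cite{Ershov}).

\begin{theorem}[Ax--Kochen, Ershov]\label{thm:ake}
  Two henselian valued fields with the same value group and the same
  residue field of characteristic~$0$ are elementarily equivalent.
\end{theorem}


\section{A minimum principle}\label{sec:minimum}

All the zeros found in this paper come from the following

\begin{lemma}\label{lemma:minimum}
  Let $E\ne0$ and $T_1,\ldots,T_r$ be finite dimensional $R$-vector
  spaces, and let $\Phi_j\colon E\to T_j$ be homogeneous polynomial maps
  of degrees $d_j\ge1$.  Suppose that for every $z\in E$ there are
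  finitely many vectors $v_a\in E$, not all zero, such that
  \begin{enumerate}[(i)]
  \item $\Phi_j'(z;v_a)=0$ for all $j$ and $a$;
  \item $\sum_a\Phi_j''(z;v_a)=0$ for all $j$.
  \end{enumerate}
  Then the $\Phi_j$ have a common zero in $E\smallsetminus\{0\}$.
\end{lemma}

\begin{proof}
  Choose bases of $E$ and of the $T_j$, and write $\langle-,-\rangle$
  and $|\cdot|$ for the standard inner products and lengths.  By
  lemma~\ref{lemma:extreme}, the function $\sum_j|\Phi_j|^2$ attains its
  minimum on the unit sphere of $E$ at some point $z$.  Put
  \[
    w=\sum_j d_j\,|\Phi_j(z)|^2 .
  \]
  We must show that $w=0$, so assume that $w>0$.

  Let $v$ be one of the vectors $v_a$ attached to $z$, and consider the
  rational function
  \[
    \psi(t)=\sum_j\frac{|\Phi_j(z+tv)|^2}{|z+tv|^{2d_j}}\in R(t),
  \]
  which is regular at $t=0$.  By homogeneity, for $t\in R$ near $0$,
  $\psi(t)$ is the value of $\sum_j|\Phi_j|^2$ at the unit vector
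  $(z+tv)/|z+tv|$.  Hence $\psi(t)\ge\psi(0)$ for such $t$.  Near $0$, a
  nonzero rational function has the sign of the first nonzero term of
  its Taylor series.  Applying this to $\psi-\psi(0)$, we see that in
  the Taylor series of $\psi$ the coefficient of $t$ is zero and the
  coefficient of $t^2$ is nonnegative.

  By (i) we have
  \begin{align*}
    |\Phi_j(z+tv)|^2&\equiv|\Phi_j(z)|^2
       +2t^2\langle\Phi_j(z),\Phi_j''(z;v)\rangle \pmod{t^3},\\
    |z+tv|^2&=1+2t\langle z,v\rangle+t^2|v|^2 .
  \end{align*}
  The coefficient of $t$ in $\psi$ is therefore $-2w\langle z,v\rangle$,
  and so $\langle z,v\rangle=0$.  It follows that
  $|z+tv|^{-2d_j}\equiv1-d_j|v|^2t^2\pmod{t^3}$, and the coefficient of
  $t^2$ in $\psi$ gives
  \begin{equation}\label{eq:second}
    2\sum_j\langle\Phi_j(z),\Phi_j''(z;v)\rangle\ \ge\ w\,|v|^2 .
  \end{equation}
  Now add the inequalities \eqref{eq:second} for all the vectors
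  $v=v_a$.  The left hand sides add up to $0$ by (ii), while
  $w\sum_a|v_a|^2>0$.  This is a contradiction.
\end{proof}

When a sum of squares vanishes, conditions (i) and (ii) reduce to linear
algebra.

\begin{lemma}\label{lemma:count}
  Let $S$ be an $R$-algebra, let $f_1,\ldots,f_r$ be forms over $S$ in
  $N$ variables, and let $e_0,\ldots,e_c\in S$ satisfy
  $e_0^2+\cdots+e_c^2=0$.  Let $U,E\subset S^N$ and
  $W_1,\ldots,W_r\subset S$ be finite dimensional $R$-subspaces such that
  \begin{enumerate}[(a)]
  \item $e_aU\subset E$ for all $a$, and multiplication by $e_0$ is
    injective on $U$;
  \item $f_j'(z;\nu)\in W_j$ for all $z\in E$, all $\nu\in U$ and all
    $j$;
  \item $\dim U>\sum_j\dim W_j$.
  \end{enumerate}
  Then the $f_j$ have a common zero in $E\smallsetminus\{0\}$.
\end{lemma}

\begin{proof}
  By (a) and (c) we have $E\ne0$.  Each $f_j$ restricts to a homogeneous
  polynomial map of degree $d_j$ from $E$ to a finite dimensional
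  $R$-subspace of $S$.

  Fix $z\in E$.  By (b) and (c), the linear map
  \[
    U\to W_1\oplus\cdots\oplus W_r,\qquad
    \nu\mapsto\bigl(f_1'(z;\nu),\ldots,f_r'(z;\nu)\bigr)
  \]
  has a nonzero vector $\nu$ in its kernel.  Put $v_a=e_a\nu$.  By (a),
  these vectors lie in $E$ and $v_0\ne0$.  By \eqref{eq:scaling},
  \[
    f_j'(z;v_a)=e_a\,f_j'(z;\nu)=0,\qquad
    \sum_af_j''(z;v_a)=\Bigl(\sum_ae_a^2\Bigr)f_j''(z;\nu)=0 .
  \]
  Hence lemma~\ref{lemma:minimum} applies.
\end{proof}

Note that the second derivatives of the $f_j$ impose no conditions on
$\nu$, and that the number of squares does not enter in (c).  This is why
the bounds below are the same as over an algebraically closed field.


\section{Curves without real points}\label{sec:curves}

In this section $R=\RR$, and $C$ is a smooth projective geometrically
connected curve of genus $g$ with $C(\RR)=\emptyset$.  For a divisor $D$
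on $C$ we view $H^0(D)$ as a subspace of $\RR(C)$.  Let
$Q\subset\PP^2_\RR$ be the conic $x_0^2+x_1^2+x_2^2=0$.

Every closed point of $C$ has residue field $\mathbb C$, so the class of
the quaternion algebra $(-1,-1)$ in $\Br(C)$ vanishes at all of them.  By
theorem~\ref{thm:witt} it is zero.  Hence $Q$ has a point over $\RR(C)$,
which extends to a morphism $C\to Q$.  This morphism is not constant,
since $Q(\RR)=\emptyset$.  Pulling back the coordinates, we obtain a
divisor $A$ of degree $\alpha>0$ and nonzero functions
\[
  e_0,e_1,e_2\in H^0(A)\qquad\text{with}\qquad e_0^2+e_1^2+e_2^2=0 .
\]

\begin{theorem}\label{thm:curves}
  Let $L$ be a divisor of degree $l\ge0$ on $C$, and let
  $f_1,\ldots,f_r$ be forms with coefficients in $H^0(L)$, in
  $N>d=d_1+\cdots+d_r$ variables.  Let $M$ be a divisor whose degree $m$
  satisfies
  \[
    m\ge\alpha+2g-1\qquad\text{and}\qquad
    (N-d)\,m>(N-r)(\alpha+g-1)+rl .
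  \]
  Then the $f_j$ have a nontrivial common zero in $H^0(M)^N$.  In
  particular, $\RR(C)$ is $C_1$ for systems.
\end{theorem}

\begin{proof}
  We apply lemma~\ref{lemma:count} with $S=\RR(C)$ and
  \[
    E=H^0(M)^N,\qquad U=H^0(M-A)^N,\qquad W_j=H^0(d_jM+L-A).
  \]
  Conditions (a) and (b) are clear.  The divisors $M-A$ and $d_jM+L-A$
  have degree at least $2g-1$, so by Riemann--Roch
  \[
    \dim U=N(m-\alpha+1-g),\qquad
    \sum_j\dim W_j=dm+r(l-\alpha+1-g).
  \]
  Thus (c) is the second inequality in the statement.  For the last
  assertion, note that any finite subset of $\RR(C)$ lies in $H^0(L)$
  for some effective $L$, and that both inequalities hold for large $m$.
\end{proof}

Over a $C_1$ field of characteristic~$0$, every smooth projective
geometrically rational surface has a rational point, by a theorem of
Manin and Colliot-Th\'el\`ene (see \cite{Kollar}, IV.6.8).  Hence

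\begin{corollary}
  Every smooth projective geometrically rational surface over $\RR(C)$
  has a rational point.
\end{corollary}

For forms with constant coefficients, the theorem produces curves on real
varieties.

\begin{corollary}\label{cor:rational}
  Let $Z\subset\PP^{N-1}_\RR$ be defined by forms of degrees
  $d_1,\ldots,d_r$ with $d=\sum_jd_j<N$, and suppose that
  $Z(\RR)=\emptyset$.  Let $m$ be an even integer with $m>(N-r)/(N-d)$.
  Then there is a nonconstant morphism $Q\to Z$ whose image has degree at
  most $m$.
\end{corollary}

\begin{proof}
  Take $C=Q$, so that $g=0$ and we may take $\alpha=2$.  Let $L=0$ and
  $M=(m/2)A$.  Since $m>1$, the hypotheses of theorem~\ref{thm:curves}
  hold.  A nontrivial zero in $H^0(M)^N$ defines a morphism $Q\to Z$
  under which $\mathcal O(1)$ pulls back to a line bundle of degree at
  most $m$.  If this morphism were constant, its image would be a real
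  point of $Z$.
\end{proof}

\begin{example}
  A real quartic in $\PP^4$ without real points contains a geometrically
  rational curve of degree at most $6$.
\end{example}


\section{Varieties of arbitrary dimension}\label{sec:main}

We return to an arbitrary real closed field $R$, and prove Lang's
conjecture.

\begin{theorem}\label{thm:main}
  Let $F$ be a nonreal field of transcendence degree at most $n$ over
  $R$.  Then $F$ is $C_n$ for systems.
\end{theorem}

\begin{proof}
  Let $f_1,\ldots,f_r$ be forms over $F$ in $N>\sum_jd_j^n$ variables.
  Write $e_0^2+\cdots+e_c^2=0$ in $F$ with $e_0=1$.  Let $V\subset F$ be
  the $R$-span of the $e_a$ and of the coefficients of the $f_j$, and put
  $h(m)=\dim_RV^m$.  By lemma~\ref{lemma:hilbert} there is an $m\ge1$
  with
  \begin{equation}\label{eq:maincount}
    N\,h(m-1)>\sum_jh(d_jm).
  \end{equation}
  We apply lemma~\ref{lemma:count} with $S=F$ and
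  \[
    E=(V^m)^N,\qquad U=(V^{m-1})^N,\qquad W_j=V^{d_jm}.
  \]
  Condition (a) holds because $e_a\in V$ and $e_0=1$.  Each term of
  $f_j'(z;\nu)$ is an integer multiple of the product of a coefficient of
  $f_j$, of $d_j-1$ entries of $z$, and of one entry of $\nu$.  Since
  $1+(d_j-1)m+(m-1)=d_jm$, we get (b).  Finally, (c) is
  \eqref{eq:maincount}.
\end{proof}

In geometric terms, the $C_n$ property of a real function field can be
tested at the closed points.

\begin{corollary}\label{cor:hasse}
  Let $X$ be a smooth integral variety of dimension $n$ over $R$.  The
  following are equivalent:
  \begin{enumerate}[(i)]
  \item every closed point of $X$ has algebraically closed residue field,
    that is, $X(R)=\emptyset$;
  \item $R(X)$ is $C_n$ for systems;
  \item $R(X)$ is $C_i$ for some $i$.
  \end{enumerate}
  When they hold, the largest dimension of an anisotropic quadratic form
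  over $R(X)$ is exactly $2^n$.
\end{corollary}

\begin{proof}
  Theorems~\ref{thm:artinlang} and \ref{thm:main} show that (i) implies
  (ii), and (ii) clearly implies (iii).  If (iii) holds, then some sum of
  squares is isotropic, so $R(X)$ is nonreal and (i) follows from
  theorem~\ref{thm:artinlang}.

  For the last assertion, let $x_1,\ldots,x_n$ be regular parameters at a
  closed point of $X$.  They define a valuation on $R(X)$ with value group
  $\ZZ^n$, for which the values of the $x_i$ form a basis.  For any
  $d\ge1$, the form
  \[
    \sum_{I\in\{0,\ldots,d-1\}^n}x^I\,z_I^d
  \]
  in $d^n$ variables is anisotropic, because the values of its nonzero
  terms are distinct modulo $d\ZZ^n$.  Now take $d=2$.
\end{proof}

The proof also shows that the bound $d^n$ in Lang's conjecture is optimal
for every such $X$ and every $d$.


\section{Laurent series fields}\label{sec:laurent}

Fix $s\ge0$ and put $K=R((t_1))\cdots((t_s))$.  Although $K$ has infinite
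transcendence degree over $R$ when $s>0$, it behaves as if this degree
were $s$:

\begin{theorem}\label{thm:laurent}
  Let $F$ be a nonreal field of transcendence degree at most $n$ over
  $K$.  Then $F$ is $C_{n+s}$ for systems.
\end{theorem}

The proof transfers a statement with degree bounds from a smaller field.
We say that a field $k$ has \emph{property $P_s$} if the following holds.
Suppose we are given
\begin{itemize}
\item a graded $k$-algebra $S=\bigoplus_{i\ge0}S_i$ with
  $h(i)=\dim_kS_i<\infty$ for all $i$, and an integer $m\ge1$;
\item elements $e_0,\ldots,e_c\in S_1$ with $\sum_ae_a^2=0$, such that
  multiplication by $e_0$ is injective on $S_{m-1}$;
\item forms $f_1,\ldots,f_r$ in $N$ variables with coefficients in $S_1$,
  such that
  \begin{equation}\label{eq:P}
    N\,h(m-1)>\sum_jd_j^s\,h(d_jm).
  \end{equation}
\end{itemize}
Then the $f_j$ have a nontrivial common zero in $S_m^N$.

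Only the pieces $S_i$ with $i\le\tau=1+m\max_jd_j$ are involved here, so
we may always assume that $S_i=0$ for $i>\tau$.  Once the integers $m$,
$c$, $N$, $r$, $d_j$ and $h(0),\ldots,h(\tau)$ are fixed, the algebra $S$
is described by finitely many structure constants, and the assertion is a
first order sentence about the field $k$.  Hence $P_s$ is preserved by
elementary equivalence.

\begin{lemma}\label{lemma:P}
  A field $k$ of transcendence degree at most $s$ over $R$ has property
  $P_s$.
\end{lemma}

\begin{proof}
  Choose $k$-bases of $S_0,\ldots,S_\tau$.  Let $\Lambda\subset k$ be the
  $R$-span of $1$, of the structure constants of $S$, and of the
  coordinates of the $e_a$ and of the coefficients of the $f_j$.  Put
  $\eta(b)=\dim_R\Lambda^b$, and let $S_i[b]$ be the set of elements of
  $S_i$ whose coordinates lie in $\Lambda^b$.  Then
  \[
    \dim_RS_i[b]=h(i)\,\eta(b),\qquad
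    S_i[b]\cdot S_{i'}[b']\subset S_{i+i'}[b+b'+1],
  \]
  and $S_1[1]$ contains the $e_a$ and the coefficients of the $f_j$.

  For $b\ge2$, we apply lemma~\ref{lemma:count} to the $R$-algebra $S$
  with
  \[
    E=S_m[b]^N,\qquad U=S_{m-1}[b-2]^N,\qquad
    W_j=S_{d_jm}[\,d_j(b+1)\,].
  \]
  Condition (a) is immediate.  Each term of $f_j'(z;\nu)$ is an integer
  multiple of a product of $d_j+1$ factors: one in $S_1[1]$, $d_j-1$ in
  $S_m[b]$, and one in $S_{m-1}[b-2]$.  It thus lies in
  $S_{d_jm}[d_jb+d_j-1]\subset W_j$, which gives (b).  Condition (c) reads
  \[
    N\,h(m-1)\,\eta(b-2)>\sum_jh(d_jm)\,\eta(d_jb+d_j),
  \]
  and it holds for large $b$ by \eqref{eq:P} and
  lemma~\ref{lemma:hilbert}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:laurent}]
  The field $K$ carries a henselian valuation with residue field $R$ and
  value group $\ZZ^s$, ordered lexicographically.  Let $k$ be the
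  henselization of $R(t_1,\ldots,t_s)$ for the induced valuation.  It has
  the same residue field and value group as $K$, and transcendence degree
  $s$ over $R$.  By lemma~\ref{lemma:P} and theorem~\ref{thm:ake}, $K$ has
  property $P_s$.

  Let $f_1,\ldots,f_r$ be forms over $F$ in $N>\sum_jd_j^{n+s}$
  variables.  Write $\sum_ae_a^2=0$ in $F$ with $e_0=1$, and let $V$ be
  the $K$-span of the $e_a$ and of the coefficients of the $f_j$.
  Consider the graded $K$-algebra $S=\bigoplus_iV^iT^i\subset F[T]$, the
  elements $e_aT\in S_1$, and the forms $Tf_j$.  By
  lemma~\ref{lemma:hilbert}, inequality \eqref{eq:P} holds for large $m$.
  Property $P_s$ then gives a nontrivial common zero of the $Tf_j$ in
  $S_m^N$.  Dividing it by $T^m$, we obtain a nontrivial common zero of
  the $f_j$ in $F^N$.
\end{proof}


\section{Quadratic forms over real fields}\label{sec:u}

We now allow $F$ to have orderings.  No sum of squares need vanish, but
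lemma~\ref{lemma:minimum} can still be used for a quadratic form $q$ when
a multiple of $q$ has a large totally isotropic subspace.  Write
$c\times q$ for the orthogonal sum of $c$ copies of $q$.

\begin{theorem}\label{thm:witt-index}
  Let $F$ be any field of transcendence degree at most $n$ over $R$, and
  let $q$ be an anisotropic quadratic form over $F$.  Then, for every
  $c\ge1$, each totally isotropic subspace of $c\times q$ has dimension at
  most $2^nc$.
\end{theorem}

\begin{proof}
  Let $N=\dim q$.  Suppose that $w_1,\ldots,w_\ell$ is a basis of a
  totally isotropic subspace of $c\times q$, with $\ell>2^nc$.  Write
  $w_k=(w_{k1},\ldots,w_{kc})$ with $w_{ka}\in F^N$.  Let $V$ be the
  $R$-span of $1$, of the coefficients of $q$ and of the entries of the
  $w_{ka}$, and put $h(m)=\dim_RV^m$.  By lemma~\ref{lemma:hilbert} there
  is an $m\ge1$ with
  \begin{equation}\label{eq:ucount}
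    \ell\,h(m-1)>c\,h(2m+1).
  \end{equation}
  We check the hypotheses of lemma~\ref{lemma:minimum} for the map
  $q\colon E=(V^m)^N\to V^{2m+1}$.

  Fix $z\in E$.  For $\nu\in(V^{m-1})^\ell$, set
  \[
    v_a=\sum_k\nu_kw_{ka}\in E\qquad(1\le a\le c).
  \]
  Each $q'(z;v_a)$ lies in $V^{2m+1}$ and depends $R$-linearly on $\nu$.
  By \eqref{eq:ucount} we can choose $\nu\ne0$ such that $q'(z;v_a)=0$ for
  all $a$.  The $v_a$ are not all zero, because the $w_k$ are linearly
  independent over $F$.  Moreover $q''(z;v)=q(v)$, so
  \[
    \sum_aq''(z;v_a)=(c\times q)\Bigl(\sum_k\nu_kw_k\Bigr)=0 .
  \]
  Lemma~\ref{lemma:minimum} now shows that $q$ is isotropic, a
  contradiction.
\end{proof}

Following \cite{EL}, the \emph{$u$-invariant} $u(F)$ is the supremum of
the dimensions of the anisotropic forms $q$ over $F$ such that $c\times q$
is hyperbolic for some $c\ge1$.  Over a nonreal field every form has a
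hyperbolic multiple, and this is the usual $u$-invariant.

\begin{corollary}\label{cor:u}
  Let $F$ be a field of transcendence degree at most $n$ over $R$.  Then
  $u(F)\le2^{n+1}$, and $u(F)\le2^n$ if $F$ is nonreal.
\end{corollary}

\begin{proof}
  If $c\times q$ is hyperbolic, it has a totally isotropic subspace of
  dimension $\frac c2\dim q$.  So the first bound follows from
  theorem~\ref{thm:witt-index}.  The second is the case $r=1$, $d_1=2$ of
  theorem~\ref{thm:main}.
\end{proof}


\end{document}
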